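\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\cF}{\mathcal F}
\newcommand{\cW}{\mathcal W}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathsf P}
\newcommand{\EE}{\mathsf E}
\newcommand{\id}{\mathbf 1}
\newcommand{\bh}{\mathbf h}
\newcommand{\bm}{\mathbf m}
\newcommand{\e}{\varepsilon}
\newcommand{\wh}{\widehat}
\newcommand{\wc}{\xrightarrow{\mathcal D}}
\newcommand{\wcs}{\xrightarrow{\mathcal D^*}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\title{The discrepancy of $(n^2x)$: exact almost everywhere order\\
and an invariance principle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $D_N(x)$ be the discrepancy of the points $x,4x,\dots,N^2x$ modulo one,
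where $x\in\RR^s$, and let $g$ be positive and nondecreasing. We prove that
$D_N(x)=O(N^{-1/2}g(N))$ for almost every $x$ if and only if
$\sum_N1/(Ng(N)^4)<\infty$. Thus the critical power of $\log N$ is $1/4$ in
every dimension. For $s=1$ and random $x$, the empirical process of these
points converges in outer distribution, uniformly over the unit ball of
$q$-variation for $q<2$, and in $p$-variation norm for $p>2$. As applications
we obtain a limit law for $\sqrt N D_N$ and discrepancy bounds for higher
powers.
\end{abstract}

\section{Introduction}

Let $s$ be a positive integer and let $x\in\RR^s$. Write $\{x\}\in[0,1)^s$ for
the vector of fractional parts. The \emph{discrepancy} of the first $N$ terms
of the sequence $(n^2x)$ is
$$
D_N(x):=\sup_B\Big|\frac1N\sum_{n=1}^N\id_B(\{n^2x\})-\mathrm{vol}(B)\Big|,
$$
where $B$ runs over all products of $s$ subintervals of $[0,1)$. By Weyl's
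theorem $D_N(x)\to0$ for almost every $x$. The problem considered here is to
find the exact rate.

For the linear sequence $(nx)$ the corresponding problem was solved by
Khinchin \cite{Kh} when $s=1$ and by Beck \cite{Beck} for every $s$. For
lacunary sequences it was solved by Philipp \cite{Ph}. Few other cases are
known; see the survey \cite{Ai}. For the squares, the best published upper
bound that we know of is the one which R.~C.~Baker \cite{Ba} proved for all
increasing integer sequences. For $s=1$ it reads
$$
D_N(x)=O\big(N^{-1/2}(\log N)^{3/2+\e}\big)\quad\mbox{almost everywhere},
$$
and the same method gives the exponent $s+1/2+\e$ in dimension $s$. For one
fixed test function of bounded variation, the exponent was lowered to $1/2+\e$
by Aistleitner, Berkes and Seip \cite{ABS}; see also \cite{LR}. In the other
direction, the work of Fiedler, Jurkat and K\"orner \cite{FJK} on theta sums
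shows that the exponent is at least $1/4$. Our main result closes this gap.

\begin{theorem}\label{main}
Let $s\ge1$ and let $g$ be a positive nondecreasing function on the positive
integers. For almost every $x\in\RR^s$,
$$
\limsup_{N\to\infty}\frac{\sqrt N\,D_N(x)}{g(N)}=0\quad\mbox{or}\quad\infty
$$
according as the series
\begin{equation}\label{series}
\sum_{N=1}^\infty\frac1{Ng(N)^4}
\end{equation}
converges or diverges. In particular, for almost every $x$ the bound
$D_N(x)=O(N^{-1/2}(\log N)^{1/4+\e})$ holds for each $\e>0$ and fails for
$\e=0$.
\end{theorem}

For $s=1$ we also prove counterparts of the theorems of Donsker and of
Kolmogorov and Smirnov (Theorems \ref{uniform} and \ref{pvar}, Corollary
\ref{KS}). Limit laws were known for a single theta sum \cite{JVH,Ma99} and for
a single test function \cite{Ma03}. The new point is the uniformity over all
intervals, and over much larger classes.

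The form of our limit theorems and the passage to $p$-variation come from the
work of Norvai\v sa and Ra\v ckauskas \cite{NR} on linear processes. They write a weighted sum as a filter applied to simpler
sums, use summability of the filter to obtain control over the unit ball of
$q$-variation, $q<2$, and pass to $p$-variation by duality. Our Fourier expansion
resembles such a filter, in which the simpler
sums are dilates of the theta sum
$$
\theta_N(y):=\sum_{n=1}^Ne(n^2y),\qquad e(y):=e^{2\pi iy},
$$
since, formally,
\begin{equation}\label{filter}
\sum_{n=1}^N\Big(f(\{n^2x\})-\int_0^1f\Big)=\sum_{h\ne0}\wh f(h)\,\theta_N(hx).
\end{equation}
The filter $(\wh f(h))$ is not summable, even when $f$ is the indicator of an
interval. This costs Baker's method one logarithm per dimension. We show that
summability is restored when the frequencies are grouped into dyadic blocks
and each block is estimated by duality: the block of frequencies near $H$
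contributes only $O(H^{-c}\sqrt N)$ in weak $L^4$, uniformly in $N$. The
absence of any factor $\log N$ in this estimate gives both the exact criterion
and the limit theorems.

Section \ref{Notation} fixes the notation and states the remaining results.
Finitely many frequencies are treated in Section \ref{Marginals}, and the block
estimate is proved in Section \ref{Equi}. Theorem \ref{main} is deduced in
Section \ref{ProofMain} and the other theorems in Section \ref{ProofRest}. Two
applications follow in Section \ref{Applications}.

\section{Notation and results}\label{Notation}

We regard $x$ as a random variable, uniformly distributed on $[0,1]$, or on
$[0,1]^s$ in Section \ref{ProofMain}. The distance from $y\in\RR$ to the
nearest integer is $\|y\|$. The notation $A\ll B$ means $|A|\le CB$. The
constants $C$ and $c>0$ may depend on fixed parameters such as $q$, $s$ and
$\e$, but never on $N$ or $H$. For a random variable $Z$ let
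$$
\|Z\|_{4,\infty}:=\sup_{R>0}R\,\PP(|Z|>R)^{1/4}.
$$
If $|Z|$ is not known to be measurable, it is replaced by its measurable cover.
We use the standard inequalities
\begin{equation}\label{triangle}
\|Z\|_2\ll\|Z\|_{4,\infty}\le\|Z\|_4,\qquad
\Big\|\sum_iZ_i\Big\|_{4,\infty}\le\frac43\sum_i\|Z_i\|_{4,\infty}.
\end{equation}

For $1\le q<\infty$ and $f\colon[0,1]\to\RR$, let $v_q(f)$ be the supremum of
$\sum_i|f(t_i)-f(t_{i-1})|^q$ over all partitions of $[0,1]$. The functions
with $v_q(f)<\infty$ form a Banach space $\cW_q[0,1]$ under the norm
$\|f\|_{[q]}:=\sup|f|+v_q(f)^{1/q}$. Its unit ball is denoted by $\cF_q$. The
space of bounded functions on $\cF_q$ is $\ell^\infty(\cF_q)$, with the
supremum norm $\|\cdot\|_{\cF_q}$. These spaces are not separable, so we use
convergence in outer distribution \cite[Section 1.3]{VW}. Thus $Z_N\wcs Z$ means
that $Z$ is Borel measurable with separable range and that
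$\EE^*\Psi(Z_N)\to\EE\Psi(Z)$ for every bounded continuous $\Psi$.

Let $s=1$. Each $f$ is extended from $[0,1)$ to $\RR$ with period one, and we put
$$
\nu_N(f):=\sum_{n=1}^N\Big(f(n^2x)-\int_0^1f\Big),\qquad
S_N(t):=\nu_N(\id_{[0,t]}),\quad t\in[0,1].
$$

\begin{theorem}\label{maximal}
Let $1\le q<2$. Then
$\big\|\max_{M\le N}\|\nu_M\|_{\cF_q}\big\|_{4,\infty}\ll\sqrt N$. Moreover,
Theorem {\rm\ref{main}} holds for $s=1$ with $N^{-1}\|\nu_N\|_{\cF_q}$ in place
of $D_N$.
\end{theorem}

\begin{theorem}\label{uniform}
Let $1\le q<2$. There is a Borel measurable random element $\nu$ of a separable
subspace of $\ell^\infty(\cF_q)$ such that
$$
N^{-1/2}\nu_N\wcs\nu\quad\mbox{in $\ell^\infty(\cF_q)$ as $N\to\infty$.}
$$
\end{theorem}

\begin{theorem}\label{pvar}
Let $2<p<\infty$ and $S(t):=\nu(\id_{[0,t]})$. Then
$$
N^{-1/2}S_N\wcs S\quad\mbox{in $\cW_p[0,1]$ as $N\to\infty$.}
$$
\end{theorem}

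The limit $\nu$ is a random linear functional, given by the series
(\ref{limit}) below. It is not Gaussian, by Corollary \ref{KS}. Theorem
\ref{pvar} comes from Theorem \ref{uniform} through the following duality.

\begin{lemma}[{\cite[Theorem 6]{NR}}]\label{duality}
Let $1<p,q<\infty$ and $1/p+1/q=1$. For a bounded linear functional $L$ on
$\cW_q[0,1]$ put $(TL)(t):=L(\id_{[0,t]})$. Then
$\|TL\|_{[p]}\le5\|L\|_{\cF_q}$.
\end{lemma}

Indeed, a step function $\sum_ib_i\id_{(t_{i-1},t_i]}$ has norm at most
$3(\sum_i|b_i|^q)^{1/q}$ in $\cW_q[0,1]$. So $v_p(TL)^{1/p}\le3\|L\|_{\cF_q}$
by the duality of $\ell^p$ and $\ell^q$, while $\sup|TL|\le2\|L\|_{\cF_q}$.

The divergence half of Theorem \ref{main} rests on a known result.

\begin{theorem}[Fiedler, Jurkat and K\"orner \cite{FJK}]\label{FJK}
If $g$ is positive and nondecreasing and {\rm(\ref{series})} diverges, then
$\limsup_N|\theta_N(x)|/(\sqrt Ng(N))=\infty$ for almost every $x\in\RR$.
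\end{theorem}

\section{Convergence of finite dimensional distributions}\label{Marginals}

We need the following special case of Marklof's limit theorem.

\begin{theorem}[Marklof \cite{Ma03}]\label{Marklof}
For every real trigonometric polynomial $f$, the random variables
$N^{-1/2}\nu_N(f)$ converge in distribution as $N\to\infty$.
\end{theorem}

By (\ref{filter}), the Cram\'er--Wold device and Kolmogorov's extension
theorem, there are complex random variables $\Theta_1,\Theta_2,\dots$ such that
\begin{equation}\label{fdd}
\big(N^{-1/2}\theta_N(hx)\big)_{1\le h\le H}\wc(\Theta_h)_{1\le h\le H}
\quad\mbox{for each fixed $H$.}
\end{equation}

Fix a smooth even real function $\varphi$ which vanishes outside $(-1,1)$ and
has $\varphi(0)=1$. For $j\ge0$ let
$V_j(u):=\sum_{h\in\ZZ}\varphi(2^{-j}h)e(hu)$. Then $V_0=1$, and Poisson
summation gives
\begin{equation}\label{kernel}
\int_0^1V_j=1,\qquad|V_j(u)|\ll2^j(1+2^j\|u\|)^{-3}.
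\end{equation}
The truncated filters are
\begin{align*}
\nu_{N,j}(f)&:=\nu_N(V_j*f)
=2\,\mathrm{Re}\sum_{1\le h<2^j}\varphi(2^{-j}h)\wh f(h)\theta_N(hx),\\
\nu_{\infty,j}(f)&:=2\,\mathrm{Re}\sum_{1\le h<2^j}\varphi(2^{-j}h)\wh f(h)\Theta_h.
\end{align*}
They are images of finite dimensional vectors under a fixed linear map into
$\ell^\infty(\cF_q)$. So (\ref{fdd}) has the following consequence.

\begin{proposition}\label{finite}
As $N\to\infty$, $N^{-1/2}\nu_{N,j}\wc\nu_{\infty,j}$ in $\ell^\infty(\cF_q)$,
jointly for any finite set of indices $j$.
\end{proposition}

\section{Asymptotic equicontinuity}\label{Equi}

Throughout this section $N\ge2$ and $2\le H\le2N^6$ are integers, $1\le q<2$,
and $p\in(2,\infty]$ is the conjugate exponent. Sums over $h\le H$ start at
$h=1$. Define
$$
B_{H,q}(x,y):=\frac1{\sqrt N\,H^{1/q}}\max_{M\le N}
\Big\|\sum_{h\le H}\theta_M(hx+y)e(h\,\cdot)\Big\|_{L^p[0,1]}.
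$$
We consider two cases, of which the second is needed only when $s\ge2$:
\begin{itemize}
\item[$(a)$] $y=0$;
\item[$(b)$] $y$ is uniformly distributed modulo one and independent of $x$.
\end{itemize}

\begin{theorem}\label{block}
There is $c=c(q)>0$ such that $\|B_{H,q}\|_{4,\infty}\ll H^{-c}$ in both cases.
\end{theorem}

The proof has two parts. First, the sums $\theta_M(hx+y)$ are seldom large for
many $h$ at once. Second, for most $(x,y)$ they do not correlate with any
linear phase in $h$. These facts are proved in Sections \ref{Large} and
\ref{Cancel}, after some preparation.

\subsection{Elementary bounds}

Let $\tau(r)$ be the number of positive divisors of $r$, and $\tau_H(r)$ the
number of those which do not exceed $H$. Clearly
$\tau_H(rr')\le\tau_H(r)\tau_H(r')$. For each fixed $k\ge1$ and all $X>0$,
\begin{equation}\label{divisor}
\sum_{r\le X}\tau_H(r)^k\le\sum_{h_1,\dots,h_k\le H}
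\frac X{\mathrm{lcm}(h_1,\dots,h_k)}
\le X\sum_{m\le H^k}\frac{\tau(m)^k}m\ll X(\log H)^{2^k}.
\end{equation}
Also, for all $x\in\RR$ and $Q,\rho>0$,
\begin{equation}\label{primitive}
\#\{(r,a)\in\ZZ^2\colon\gcd(r,a)=1,\ 1\le r\le\rho Q,\ |rx-a|\le\rho/Q\}
\le1+4\rho^2.
\end{equation}
To see this, order the pairs by slope. Consecutive pairs form with the origin
non-overlapping triangles of area at least $1/2$, and all of these lie in a
parallelogram of area $2\rho^2$.

For $L\ge1$ put
$$
\theta^*_L(y):=\sup_I\Big|\sum_{n\in I}e(n^2y)\Big|,\qquad
\mu_L(y):=\max_{r\ge1}\Big(\frac rL+L\|ry\|\Big)^{-1/2},
$$
where $I$ runs over the real intervals of length at most $L$. By Dirichlet's
approximation theorem $\mu_L^2\ge1/2$. The next lemma is a classical form of
Weyl's inequality. A similar dyadic treatment of the sharp cutoff is used in
\cite{CM}.

\begin{lemma}\label{Weyl}
For $L\ge1$ we have $\theta_L^*\ll\sum_{1\le2^i\le L}2^{i/2}\mu_{2^i}$ and
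$\|\theta_L^*\|_{4,\infty}\ll\sqrt L$.
\end{lemma}

\begin{proof}
Let $\ell\ge1$, and let $w$ be a real function supported in an interval of
length $O(\ell)$, with $w^{(j)}\ll\ell^{-j}$ for $j=0,1,2$. Squaring and
summing by parts twice, we get
$$
\Big|\sum_nw(n)e(n^2y)\Big|^2
\le\sum_k\Big|\sum_nw(n+k)w(n)e(2kny)\Big|
\ll\ell\sum_{|k|\ll\ell}(1+\ell\|2ky\|)^{-2}.
$$
The lattice $\{(r/\ell,\ell(ry-a))\colon r,a\in\ZZ\}$ has covolume one, and its
shortest nonzero vector has length of order $\mu_\ell(y)^{-2}$. Hence it has
$O(\mu_\ell(y)^2)$ points in each unit square, and the right side above is
$O(\ell\mu_\ell(y)^2)$. Except at $O(1)$ integers, the indicator of $I$ is a
sum of such weights, with $O(1)$ weights for each $\ell=2^i\le L$. This proves
the first assertion. The second follows from (\ref{triangle}), because
$$
\PP(\mu_\ell>R)\le\sum_{r<\ell/R^2}\frac2{\ell R^2}\le2R^{-4}.\qedhere
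$$
\end{proof}

\subsection{Large values}\label{Large}

Let
$$
A_H:=\Big(\frac1{NH}\sum_{h\le H}\theta_N^*(hx+y)^2\Big)^{1/2},
\qquad\vartheta:=1-\frac2p\in(0,1].
$$
By Lemma \ref{Weyl}, $\|A_H\|_2\ll1$. The Cauchy--Schwarz inequality,
Parseval's identity and the inequality
$\|\cdot\|_p\le\|\cdot\|_\infty^\vartheta\|\cdot\|_2^{1-\vartheta}$ give
\begin{equation}\label{interp}
B_{H,1}\le A_H,\qquad B_{H,q}\le B_{H,1}^\vartheta A_H^{1-\vartheta}\le A_H.
\end{equation}

\begin{lemma}\label{large}
For each $\e\in(0,1/5]$ there is $C\ge1$ such that, in both cases,
$$
\big\|A_H\id_{\{A_H>CH^\e\}}\big\|_{4,\infty}\ll H^{-\e}.
$$
\end{lemma}

\begin{proof}
\emph{Case $(a)$.} For $L\ge1$ let $\alpha_L:=H^{-1}\sum_{h\le H}\mu_L(hx)^2$.
By Lemma \ref{Weyl} and Minkowski's inequality,
$A_H\ll\sum_{2^i\le N}(2^i/N)^{1/2}\alpha_{2^i}^{1/2}$. In view of
(\ref{triangle}), it is enough to show that, uniformly in $L$,
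\begin{equation}\label{large1}
\alpha_L^{1/2}\ll H^\e+Z_L,\quad\mbox{where }\|Z_L\|_{4,\infty}\ll H^{-1/5}.
\end{equation}

Put $Q:=L\sqrt H$. For a coprime pair $v=(r,a)$ with $r\ge1$ write
$|v|:=r/Q+Q|rx-a|$. For each $h\le H$ there is a coprime pair $(r',a')$ with
$r'\ge1$ and
$$
\mu_L(hx)^{-2}=r'/L+L|r'hx-a'|\le2.
$$
Write $(r'h,a')=kv$ with $v=(r,a)$ coprime. Then $k=\gcd(h,a')\le H$ and
$r'\ge kr/H$. Hence $\mu_L(hx)^{-2}\ge k|v|/\sqrt H$, and in particular
$|v|\le2\sqrt H$. Since $h$ divides $kr$, given $k$ and $v$ arise from at most
$\tau(k)\tau_H(r)$ values of $h$. Therefore
$$
\alpha_L\le\frac1{\sqrt H}\sum_{k\le H}\frac{\tau(k)}k
\sum_{|v|\le2\sqrt H}\frac{\tau_H(r)}{|v|}.
$$
By (\ref{primitive}), at most five pairs have $|v|\le1$, and the sum of
$1/|v|$ over $1<|v|\le2\sqrt H$ is $O(\sqrt H)$. So
\begin{equation}\label{large2}
\alpha_L\ll(\log H)^2\big(U_1+H^{-1/2}U_2\big),
\end{equation}
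where
$$
U_1:=\max\{\tau_H(r)\colon r\le2LH,\ \|rx\|\le2/L\},\qquad
U_2:=\sup_{r\ge1}\frac{\tau_H(r)}{r/Q+Q\|rx\|}.
$$
By (\ref{divisor}), $\EE U_1^k\le(4/L)\sum_{r\le2LH}\tau_H(r)^k\ll H^2$ for
each fixed $k$. Taking $k$ large in terms of $\e$, we obtain
\begin{equation}\label{large3}
\EE U_1^2\id_{\{U_1>H^\e\}}\ll H^{-1}.
\end{equation}
If $U_2>u$, then some $r<Q\tau_H(r)/u$ satisfies $\|rx\|<\tau_H(r)/(Qu)$.
By (\ref{divisor}) again,
\begin{equation}\label{large4}
\PP(U_2>u)\le\frac2{Qu}\sum_{r\ge1}\tau_H(r)^3
\min\Big\{1,\Big(\frac Q{ur}\Big)^2\Big\}\ll\frac{(\log H)^8}{u^2}.
\end{equation}
Now (\ref{large1}) follows from (\ref{large2})--(\ref{large4}) with
$Z_L:=(\log H)(U_1^{1/2}\id_{\{U_1>H^\e\}}+H^{-1/4}U_2^{1/2})$.

\emph{Case $(b)$.} The variables $\xi_h:=\theta_N^*(hx+y)^2/N$ are pairwise
independent, and $\PP(\xi_h>u)\ll u^{-2}$. For $u>0$ let
$\xi_h':=\xi_h\id_{\{u/2<\xi_h\le Hu\}}$. Then $\EE\xi_h'\ll1/u$ and
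$\EE\xi_h'^2\ll\log H$. If $A_H^2>u$, then either some $\xi_h$ exceeds $Hu$, or
$\sum_h\xi_h'>Hu/2$. Hence
$$
\PP(A_H^2>u)\ll\frac H{(Hu)^2}+\frac{H\log H+H^2/u^2}{(Hu)^2}
\ll\frac1{u^2}\Big(\frac{\log H}H+\frac1{u^2}\Big).
$$
For $u\ge H^{2\e}$ this is $O(H^{-4\e}u^{-2})$, as required.
\end{proof}

\subsection{Cancellation between the dilates}\label{Cancel}

Put $K:=\lceil H^{1/200}\rceil$. For $1\le k\le K$ choose a smooth function
$w_k\colon\RR\to[0,1]$ which vanishes outside $(0,k/K)$, equals one on
$[1/(3K),(k-1/3)/K]$, is monotone on the two remaining intervals, and satisfies
$w_k^{(j)}\ll K^j$ for each fixed $j$. Let
$$
F_k(y):=\frac1{\sqrt N}\sum_nw_k\Big(\frac nN\Big)e(n^2y),\qquad
b_k:=\sup_t\Big|\frac1H\sum_{h\le H}F_k(hx+y)e(ht)\Big|,
$$
and let $F_0:=0$. The function $w_k$ is an average of indicators of intervals.
Therefore $|F_k|\le\theta_N^*/\sqrt N$, and
$|\theta_M-\sqrt NF_k|\le2\theta^*_{2N/K}$ when $k=\lfloor KM/N\rfloor$. By
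Lemma \ref{Weyl},
\begin{equation}\label{smooth}
\|F_k\|_{4,\infty}\ll1,\qquad
B_{H,1}\le\max_{k\le K}b_k+Z\quad\mbox{with }\|Z\|_1\ll K^{-1/2}.
\end{equation}
In the next two lemmas $k$ is fixed and is omitted from the notation. The square
of a polynomial with frequencies $1,\dots,H$ has fewer than $2H$ frequencies.
So, by the Cauchy--Schwarz inequality,
\begin{equation}\label{fourth}
b^4\le\frac2{H^3}\int_0^1\Big|\sum_{h\le H}F(hx+y)e(ht)\Big|^4dt.
\end{equation}

The fourth moment of $F$ grows with $N$, so we cannot simply integrate
(\ref{fourth}). In case $(a)$ we discard the Farey arcs with small
denominators. On the other arcs we sum over the numerators before taking
absolute values, as in Kloosterman's form of the circle method
\cite{Kl,HB96}.

\begin{lemma}\label{cancelA}
In case $(a)$ there is a set $E\subset[0,1]$, depending only on $N$ and $H$,
such that $\PP(E)\le2/K$ and $\EE\,b^4\id_{E^c}\ll H^{-1/50}$.
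\end{lemma}

\begin{proof}
Below, $\bh$ runs over the quadruples in $\{1,\dots,H\}^4$ with
$h_1+h_2=h_3+h_4$.

Suppose first that $H>N^{3/2}$, and take $E=\emptyset$. By (\ref{fourth}),
$\EE b^4$ is at most $2H^{-3}N^{-2}$ times the number of solutions of
$$
h_1(n_1^2-n_4^2)+h_2(n_2^2-n_4^2)=h_3(n_3^2-n_4^2),\qquad1\le n_i\le N.
$$
At most $H^3N$ solutions have all $n_i$ equal. In any other solution one of the
three terms, say the $i$th, is nonzero. Once the five variables other than
$h_i,n_i$ are fixed, the divisor bound leaves $O(H^\e)$ choices for these two.
Thus $\EE b^4\ll N^{-1}+NH^{\e-1}\ll H^{-1/6}$.

From now on $H\le N^{3/2}$. Put $Q:=N\sqrt H$, and let $E$ be the set of $x$
with $\|rx\|\le1/Q$ for some $1\le r\le Q/K$. Then $\PP(E)\le2/K$. Let $W(x)$
be the number of coprime pairs $(r,a)$ with $Q/K<r\le Q$ and $|rx-a|\le1/Q$.
By Dirichlet's theorem and (\ref{primitive}), $\id_{E^c}\le W\le5$. Write
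$(k_1,k_2,k_3,k_4):=(h_1,h_2,-h_3,-h_4)$. Then (\ref{fourth}) gives
\begin{equation}\label{expand}
\EE\,b^4\id_{E^c}\le\frac2{H^3}\sum_{\bh}|\Sigma(\bh)|,
\end{equation}
where
$$
\Sigma(\bh):=\int_0^1W(x)\prod_{i=1}^4F(k_ix)\,dx
=\sum_{Q/K<r\le Q}\ \int_{|\beta|\le1/(rQ)}\
\sideset{}{^*}\sum_{a\bmod r}\ \prod_{i=1}^4
F\Big(k_i\Big(\frac ar+\beta\Big)\Big)\,d\beta
$$
and the star restricts $a$ to reduced residues.

\emph{Poisson summation.} Let $G(A,m;r):=\sum_{n\bmod r}e((An^2+mn)/r)$. For
$1\le|k|\le H$,
\begin{equation}\label{Poisson}
F\Big(k\Big(\frac ar+\beta\Big)\Big)=\frac{\sqrt N}r\sum_{m\in\ZZ}
G(ak,m;r)I_k(m),
\end{equation}
where $I_k(m):=\int w(u)e(k\beta N^2u^2-mNu/r)\,du$ does not depend on $a$. On
our arcs $|k\beta|N^2\le K$ and $r/N\le\sqrt H$. Integration by parts shows
that $I_k(m)\ll\min\{1,(K\sqrt H/|m|)^j\}$ for each fixed $j$. With
$Y:=K^2\sqrt H$ it follows that
\begin{equation}\label{decay}
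|I_k(m)|\le1,\qquad\sum_{|m|>Y}|I_k(m)|\ll H^{-10}.
\end{equation}
We recall two standard facts on Gauss sums. If $\delta=\gcd(A,r)$, then
\begin{equation}\label{Gauss1}
|G(A,m;r)|\le\sqrt{2r\delta}\;\id_{\{\delta\mid m\}}.
\end{equation}
If $\gcd(2A,r)=1$, then
\begin{equation}\label{Gauss2}
G(A,m;r)=\Big(\frac Ar\Big)G(1,0;r)\,e\big(-\overline{4A}\,m^2/r\big),
\qquad|G(1,0;r)|=\sqrt r,
\end{equation}
where $(\frac Ar)$ is the Jacobi symbol and the bar denotes the inverse
modulo $r$.

\emph{Exceptional quadruples.} By (\ref{Poisson})--(\ref{Gauss1}), on the
support of $W$ we have $F(k_ix)\ll Y\sqrt{NH/r}\ll H$. Since
$\|F\|_{4,\infty}\ll1$, this implies $\int_0^1W(x)|F(k_ix)|^4dx\ll\log H$. So,
by H\"older's inequality,
\begin{equation}\label{crude}
\Sigma(\bh)\ll\log H\quad\mbox{for every $\bh$.}
\end{equation}
In particular we may assume that $H$ is large. Call $\bh$ \emph{regular} if
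$\gcd(h_i,h_j)\le H^{1/48}$ for all $i\ne j$ and if, for each $i$, the product
of the distinct primes dividing $h_i$ is at least $H^{3/4}$. There are
$O(H^{2-1/48})$ pairs which violate the first condition. An integer which
violates the second has the form $u^2v$ with $v<H^{3/4}$, and there are
$O(H^{7/8})$ such integers up to $H$. Hence $O(H^{3-1/48})$ quadruples are not
regular. By (\ref{crude}) they contribute $O(H^{-1/50})$ to (\ref{expand}).

\emph{Regular quadruples.} For $\bm\in\ZZ^4$ put
$$
\mathcal S_r(\bm):=\sideset{}{^*}\sum_{a\bmod r}\ \prod_{i=1}^4G(ak_i,m_i;r),
\qquad\Phi(\bm):=\sum_{i=1}^4m_i^2\prod_{j\ne i}k_j.
$$
Write $r=r_1r_2$, where $r_2$ is the largest divisor of $r$ coprime to
$2h_1h_2h_3h_4$. By the Chinese remainder theorem,
$\mathcal S_r=\mathcal S_{r_1}\mathcal S_{r_2}$. Apply (\ref{Gauss2}) modulo
$r_2$. The four Jacobi symbols of $a$ cancel, and the sum over $a$ becomes a
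Ramanujan sum. Thus $|\mathcal S_{r_2}(\bm)|\le r_2^2\gcd(r_2,\Phi(\bm))$.
Modulo $r_1$ we apply (\ref{Gauss1}). With $\delta_i:=\gcd(h_i,r_1)$ we obtain
$$
|\mathcal S_r(\bm)|\le4r^3\sigma_r(\bm),\qquad
\sigma_r(\bm):=\frac{\gcd(r_2,\Phi(\bm))}{r_2}
\prod_{i=1}^4\delta_i^{1/2}\id_{\{\delta_i\mid m_i\}}\le H^2.
$$
Now insert (\ref{Poisson}) into $\Sigma(\bh)$. For $r>Q/K$ we have
$(rQ)^{-1}N^2r^{-4}r^3\le K^2/(HQ)$. So (\ref{decay}) yields
\begin{equation}\label{regular}
\Sigma(\bh)\ll\frac{K^2}H\Big(1+\frac1Q\sum_{r\le Q}\
\sum_{\max_i|m_i|\le Y}\sigma_r(\bm)\Big).
\end{equation}

Consider the terms with $\Phi(\bm)=0$. Then $h_i$ divides
$m_i^2\prod_{j\ne i}h_j$, so every prime factor of $h_i$ divides
$m_i\prod_{j\ne i}\gcd(h_i,h_j)$. By regularity, either $m_i=0$ or
$|m_i|\ge H^{3/4-3/48}>Y$. Thus only $\bm=0$ occurs. Comparing the exponents of
each prime, we see that
$$
\prod_i\delta_i\le\gcd(h_1h_2h_3h_4,r)\prod_{i<j}\gcd(h_i,h_j).
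$$
Therefore $Q^{-1}\sum_{r\le Q}\sigma_r(0)\le H^{1/16}\tau(h_1h_2h_3h_4)\ll H^{1/8}$.

Consider next the terms with $\Phi(\bm)\ne0$. There are $O(N^\e)$ possible
values of $r_1\le Q$, since all prime factors of $r_1$ divide
$2h_1h_2h_3h_4$. For fixed $r_1$ and $\bm$,
$$
\sum_{r_2\le Q}\frac{\gcd(r_2,\Phi(\bm))}{r_2}
\le\tau(|\Phi(\bm)|)(1+\log Q)\ll N^\e.
$$
Also $\sum_{|m|\le Y}\delta_i^{1/2}\id_{\{\delta_i\mid m\}}\le3Y$, because
$\delta_i\le H\le Y^2$. So these terms of the double sum in (\ref{regular})
total $O(Y^4N^{2\e})$. For small $\e$ we conclude that
$$
\Sigma(\bh)\ll K^2H^{-7/8}+K^{10}H^{1/2}N^{2\e-1}\ll K^{10}H^{-1/7}\ll H^{-1/50},
$$
where we used $H\le N^{3/2}$. By (\ref{expand}) the lemma follows.
\end{proof}

\begin{lemma}\label{cancelB}
In case $(b)$ we have $\EE\,b\ll H^{-1/24}$.
\end{lemma}

\begin{proof}
Let $\phi_u(y):=F(y+u)\overline{F(y)}$. For $|l|<H$ let $\mathcal H_l$ be the
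set of $h$ with $1\le h,h+l\le H$. By (\ref{fourth}) and Parseval's identity,
$$
b^4\le\frac2{H^3}\sum_{|l|<H}|\gamma_l|^2,\qquad
\gamma_l:=\sum_{h\in\mathcal H_l}\phi_{lx}(hx+y).
$$
Here $\gamma_0\ge0$ and $\EE\gamma_0\le H$. Hence
\begin{equation}\label{B1}
\EE\,b\ll H^{-1/4}+\Big(\frac1{H^3}\sum_{0<|l|<H}\EE|\gamma_l|^2\Big)^{1/4}.
\end{equation}
For $l\ne0$, integration in $y$ gives
$$
\EE|\gamma_l|^2=\sum_{m\in\ZZ}\int_0^1|\wh\phi_{lx}(m)|^2
\Big|\sum_{h\in\mathcal H_l}e(mhx)\Big|^2dx.
$$
The first factor has period $1/|l|$ in $x$. The average of the second factor
over the shifts $x\mapsto x+j/l$ is at most
$$
\#\{h,h'\le H\colon l\mid m(h-h')\}\le2H^2\gcd(m,l)/|l|.
$$
Moreover $\int_0^1|\wh\phi_u(m)|^2du\le N^{-2}\#\{1\le n,n'\le N\colon n^2-n'^2=m\}$.
Therefore
$$
\frac1{H^3}\sum_{0<|l|<H}\EE|\gamma_l|^2
\ll\frac1{HN^2}\sum_{n,n'\le N}\ \sum_{l\le H}\frac{\gcd(n^2-n'^2,l)}l.
$$
The inner sum equals $H$ if $n=n'$. Otherwise it is
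$O(\tau_H(|n-n'|)\tau_H(n+n')\log H)$. By (\ref{divisor}) the right side is
$O(N^{-1}+H^{-1}(\log H)^3)=O(H^{-1/6})$. Now apply (\ref{B1}).
\end{proof}

\subsection{Proof of Theorem \ref{block}}

In case $(a)$ we have
$\EE B_{H,1}\id_E\le\PP(E)^{1/2}\|A_H\|_2\ll K^{-1/2}$. So (\ref{smooth}) and
Lemma \ref{cancelA} give $\EE B_{H,1}\ll K^{-1/2}+(KH^{-1/50})^{1/4}$. In case
$(b)$, (\ref{smooth}) and Lemma \ref{cancelB} give
$\EE B_{H,1}\ll K^{-1/2}+KH^{-1/24}$. In both cases
$$
\EE B_{H,1}\ll H^{-1/400}.
$$
Take $\e:=\vartheta/3200$, and let $C$ be as in Lemma \ref{large}. By
(\ref{interp}) and Jensen's inequality,
$$
\EE B_{H,q}^4\id_{\{A_H\le CH^\e\}}\le(CH^\e)^4\,\EE B_{H,1}^\vartheta
\ll H^{4\e-\vartheta/400}=H^{-4\e}.
$$
On the event $\{A_H>CH^\e\}$ we use $B_{H,q}\le A_H$ and Lemma \ref{large}.
Theorem \ref{block} follows with $c=\e$.\qed

\subsection{Summing the blocks}

Let $\Delta_0f:=V_0*f=\int_0^1f$ and $\Delta_jf:=(V_j-V_{j-1})*f$ for $j\ge1$.
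For $f\in\cF_q$ and $0<u\le1$,
$$
\int_0^1|f(t+u)-f(t)|^qdt\le\int_0^u\sum_{0\le k\le1/u}
|f(t+ku+u)-f(t+ku)|^qdt\ll u.
$$
Hence (\ref{kernel}) and Minkowski's inequality give
\begin{equation}\label{LP}
\|\Delta_jf\|_{L^q[0,1]}\ll2^{-j/q},\qquad f\in\cF_q,\ j\ge0.
\end{equation}
Define $J$ by $N^6\le2^J<2N^6$. For $1\le j\le J$ the frequencies of
$\Delta_jf$ satisfy $0<|h|<2^j$. Consequently
$$
\sum_h\wh{\Delta_jf}(h)\theta_M(hx+y)
=\int_0^1\Delta_jf(-t)\sum_{0<|h|\le2^j}\theta_M(hx+y)e(ht)\,dt.
$$
By H\"older's inequality and (\ref{LP}), for all $M\le N$ and $f\in\cF_q$,
\begin{equation}\label{dual}
\sum_h\wh{\Delta_jf}(h)\theta_M(hx+y)
\ll\sqrt N\big(B_{2^j,q}(x,y)+B_{2^j,q}(-x,y)\big).
\end{equation}
The frequencies beyond $2^J$ are handled directly.

\begin{lemma}\label{tail}
There is a measurable function $R_N$ with $\|R_N\|_4\ll N^{1/p}+N^{1/4}$ such
that $\sum_{n\le N}|f-V_J*f|(n^2x)\le R_N(x)$ for all $x$ and all $f\in\cF_q$.
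\end{lemma}

\begin{proof}
By (\ref{kernel}), the $n$th term is $O(\omega_n+N^{-2})$, where $\omega_n$ is
the oscillation of $f$ on the arc with centre $n^2x$ and radius $N^{-5}$. If
these $N$ arcs are disjoint modulo one, then $\sum_n\omega_n^q\ll1$, and so
$\sum_n\omega_n\ll N^{1/p}$. The arcs fail to be disjoint on a set of $x$ of
measure at most $2N^{-3}$. On that set we use the bound $O(N)$.
\end{proof}

\begin{proposition}\label{equi}
There is $c=c(q)>0$ such that, for $0\le j\le J$,
$$
\Big\|\max_{M\le N}\|\nu_M-\nu_{M,j}\|_{\cF_q}\Big\|_{4,\infty}\ll2^{-cj}\sqrt N.
$$
\end{proposition}

\begin{proof}
Write $f-V_j*f=\sum_{j<i\le J}\Delta_if+(f-V_J*f)$. Apply (\ref{dual}) with
$y=0$ and Theorem \ref{block} to each $\Delta_if$. Apply Lemma \ref{tail} to
the last term, which has integral zero. Then sum by (\ref{triangle}).
\end{proof}

\section{Proof of Theorem \ref{main}}\label{ProofMain}

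Let $x=(x_1,\dots,x_s)$ be uniformly distributed on $[0,1]^s$. We first prove
that
\begin{equation}\label{maxD}
\Big\|\max_{M\le N}MD_M\Big\|_{4,\infty}\ll\sqrt N.
\end{equation}
We use Section \ref{Equi} with $q=1$. The indicator of a box is a tensor
product $f_1\otimes\dots\otimes f_s$ with $f_i\in3\cF_1$. The functions
$V_J*f_i$ are uniformly bounded. So, by Lemma \ref{tail}, replacing every $f_i$
by $V_J*f_i$ changes $\sum_{n\le M}\prod_if_i(n^2x_i)$ by $O(\sum_iR_N(x_i))$,
and this error has $L^4$ norm $O(N^{1/4})$. The new sum equals
\begin{equation}\label{tensor}
\sum_{0\le j_1,\dots,j_s\le J}\ \sum_{n\le M}\ \prod_{i=1}^s\Delta_{j_i}f_i(n^2x_i).
\end{equation}
The term with $j_1=\dots=j_s=0$ is $M$ times the volume of the box.

Consider any other term. By symmetry we may suppose that $j:=j_1$ is the
largest index. Expand the factors with $i\ge2$ into Fourier series. By
(\ref{LP}), the coefficients of $\Delta_{j_i}f_i$ are $O(2^{-j_i})$, and they
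vanish for $|h_i|\ge2^{j_i}$. By (\ref{dual}), the term is at most a constant
times
$$
\sqrt N\;2^{-j_2-\dots-j_s}\sum_{|h_2|<2^{j_2},\dots,|h_s|<2^{j_s}}\ \sum_{\pm}
B_{2^j,1}(\pm x_1,\,h_2x_2+\dots+h_sx_s).
$$
This bound depends neither on the box nor on $M\le N$. If $h_2=\dots=h_s=0$,
or if $s=1$, we are in case $(a)$. Otherwise we are in case $(b)$. By Theorem
\ref{block} and (\ref{triangle}), the bound has weak $L^4$ norm
$O(2^{-cj}\sqrt N)$. At most $(j+1)^s$ terms of (\ref{tensor}) have largest
index $j$, and $\sum_j(j+1)^s2^{-cj}<\infty$. This proves (\ref{maxD}).

Suppose that (\ref{series}) converges. Then $\sum_kg(2^k)^{-4}<\infty$, since
$g$ is nondecreasing. For each $\e>0$, (\ref{maxD}) gives
$$
\PP\Big(\max_{2^k\le M<2^{k+1}}\frac{\sqrt MD_M}{g(M)}>\e\Big)
\le\PP\Big(\max_{M\le2^{k+1}}MD_M>\e2^{k/2}g(2^k)\Big)\ll g(2^k)^{-4}.
$$
By the Borel--Cantelli lemma, $\sqrt ND_N/g(N)\to0$ almost everywhere.

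Suppose that (\ref{series}) diverges. Koksma's inequality, applied to the first
coordinate, gives
\begin{equation}\label{Koksma}
|\theta_N(x_1)|\ll ND_N(x).
\end{equation}
So the upper limit is infinite almost everywhere by Theorem \ref{FJK}.\qed

\section{Proofs of Theorems \ref{maximal}, \ref{uniform} and \ref{pvar}}
\label{ProofRest}

Since $\nu_{M,0}=0$, the inequality in Theorem \ref{maximal} is Proposition
\ref{equi} with $j=0$. The almost everywhere statement follows as in Section
\ref{ProofMain}, with $|\theta_N(x)|\ll\|\nu_N\|_{\cF_q}$ in place of
(\ref{Koksma}).

We turn to Theorem \ref{uniform}. By Propositions \ref{finite} and \ref{equi},
$$
\EE\|\nu_{\infty,j+1}-\nu_{\infty,j}\|_{\cF_q}
\le\liminf_{N\to\infty}N^{-1/2}\EE\|\nu_{N,j+1}-\nu_{N,j}\|_{\cF_q}\ll2^{-cj}.
$$
Hence, almost surely, the limit
\begin{equation}\label{limit}
\nu(f):=\lim_{j\to\infty}2\,\mathrm{Re}\sum_{h\ge1}\varphi(2^{-j}h)\wh f(h)\Theta_h
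\end{equation}
exists uniformly in $f\in\cF_q$, and
$\EE\|\nu-\nu_{\infty,j}\|_{\cF_q}\ll2^{-cj}$. Put $\nu:=0$ on the exceptional
null set. Then $\nu$ is Borel measurable. It takes values in the closed span of
the functionals $\mathrm{Re}\,\wh f(h)$ and $\mathrm{Im}\,\wh f(h)$, $h\ge1$,
and this span is separable.

Let $\Psi$ be a bounded Lipschitz function on $\ell^\infty(\cF_q)$. For fixed
$j$ and large $N$, Proposition \ref{equi} gives
$$
\big|\EE^*\Psi(N^{-1/2}\nu_N)-\EE\Psi(\nu)\big|
\le\big|\EE\Psi(N^{-1/2}\nu_{N,j})-\EE\Psi(\nu_{\infty,j})\big|+O(2^{-cj}).
$$
Let $N\to\infty$, using Proposition \ref{finite}, and then let $j\to\infty$.
The left side tends to zero. Bounded Lipschitz functions suffice by the
portmanteau theorem \cite[Theorem 1.3.4]{VW}, so Theorem \ref{uniform} is
proved.

For Theorem \ref{pvar} take $q:=p/(p-1)\in(1,2)$. The bounded linear
functionals on $\cW_q[0,1]$ form a closed subspace of $\ell^\infty(\cF_q)$,
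which contains all values of $\nu_N$ and of $\nu$. The convergence in Theorem
\ref{uniform} therefore holds in this subspace \cite[Theorem 1.3.10]{VW}. By
Lemma \ref{duality}, $T$ maps the subspace continuously into $\cW_p[0,1]$.
Since $S_N=T\nu_N$ and $S=T\nu$, the continuous mapping theorem
\cite[Theorem 1.3.6]{VW} completes the proof.\qed

\section{Applications}\label{Applications}

In this section $s=1$.

\subsection{A limit law for the discrepancy}

For the linear sequence $(nx)$, Kesten \cite{Ke} proved that the discrepancy,
multiplied by $N/(\log N\log\log N)$, tends in measure to a constant. For the
squares the normalization is the same as for independent points, but the limit
has a heavy tail.

\begin{corollary}\label{KS}
Let $D:=\sup_tS(t)-\inf_tS(t)$. Then $\sqrt ND_N\wc D$, with convergence of all
moments of order in $(0,4)$. There are constants $0<c<C$ such that
$cR^{-4}\le\PP(D>R)\le CR^{-4}$ for all $R\ge1$.
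\end{corollary}

\begin{proof}
We have $ND_N=\sup_tS_N(t)-\inf_tS_N(t)$, so the convergence in distribution
follows from Theorem \ref{pvar}. The upper bound for the tail and the
convergence of moments follow from (\ref{maxD}). By \cite{Ma99},
$R^4\,\PP(|\Theta_1|>R)$ has a positive limit as $R\to\infty$. Together with
(\ref{Koksma}) this gives the lower bound.
\end{proof}

\subsection{Higher powers}

Let $d\ge3$, and define $\nu_N^{(d)}$ and $D_N^{(d)}$ with $n^d$ in place of
$n^2$. By Baker's theorem and a lower bound of Aistleitner and Larcher
\cite{AL}, the correct power of $N$ in the almost everywhere order of
$D_N^{(d)}$ is $-1/2$. For these sequences Sections \ref{Large} and
\ref{Cancel} can be replaced by the following theorem of Heath-Brown
\cite{HB02}. A nonsingular integral form of degree $d$ in four variables has
$O(N^{4/3+16/(9d)+\e})$ primitive zeros in $[-N,N]^4$ which lie on no line of
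the corresponding surface. The implied constant depends only on $d$ and $\e$.

\begin{theorem}\label{higher}
Let $d\ge3$ and $1\le q<2$. Then
$\big\|\max_{M\le N}\|\nu_M^{(d)}\|_{\cF_q}\big\|_4\ll\sqrt N$. Consequently
$\EE D_N^{(d)}$ has exact order $N^{-1/2}$, and
$D_N^{(d)}=o(N^{-1/2}g(N))$ almost everywhere for every positive nondecreasing
$g$ for which {\rm(\ref{series})} converges.
\end{theorem}

\begin{proof}
We may assume that $N$ is a power of two. Define $\theta_M$ and $B_{H,q}$ with
$n^d$ in place of $n^2$ and with $y=0$, now allowing $1\le H\le2N^6$. Consider
the equation
$$
h_1n_1^d+h_2n_2^d=h_3n_3^d+h_4n_4^d,\qquad1\le n_i\le N.
$$
By Heath-Brown's theorem, summed over the common divisor of the $n_i$, it has
$O(N^{2-1/14})$ solutions off the lines, uniformly in the $h_i$. On each of the
$3d^2$ lines of a diagonal surface the four terms cancel in pairs. So the other
solutions satisfy $h_1n_1^d=h_3n_3^d$ and $h_2n_2^d=h_4n_4^d$, up to an exchange
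of the indices $3$ and $4$. The number of pairs $h,h'\le H$ whose ratio is the
$d$th power of a rational is at most
$\sum_{u,v\ge1}H/\max(u,v)^d\ll H$. Thus solutions on lines exist for only
$O(H^2)$ quadruples $\bh$. For each of these, at most $2|I|^2$ such solutions
have all $n_i$ in a given set $I$.

For $0\le i\le\log_2N$, divide $\{1,\dots,N\}$ into $2^i$ intervals $I$ of equal
length. As in (\ref{fourth}),
$$
\sum_I\EE\sup_t\Big|\frac1{H\sqrt N}\sum_{h\le H}\sum_{n\in I}e(hn^dx+ht)\Big|^4
\ll N^{-1/14}+2^{-i}H^{-1}.
$$
Each set $\{1,\dots,M\}$ is a disjoint union of such intervals, with at most one
for each $i$. Hence
$$
\|B_{H,1}\|_4\ll N^{-1/56}\log N+H^{-1/4}\ll H^{-c}.
$$
For $H=1$ this says that $\|\max_{M\le N}|\theta_M|\,\|_4\ll\sqrt N$. Define
$A_H$ with $\max_{M\le N}|\theta_M|$ in place of $\theta_N^*$. Then
$\|A_H\|_4\ll1$ and (\ref{interp}) still holds. By H\"older's inequality,
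$\|B_{H,q}\|_4\ll H^{-c\vartheta}$. Inequality (\ref{dual}) and Lemma
\ref{tail} hold for $n^d$ with the same proofs, and summation over the blocks
gives the first assertion.

The upper bounds for $D_N^{(d)}$ follow as in Section \ref{ProofMain}. Finally,
$\|\theta_N\|_2=\sqrt N$ and $\|\theta_N\|_4\ll\sqrt N$ imply
$\|\theta_N\|_1\gg\sqrt N$. So $\EE D_N^{(d)}\gg N^{-1/2}$ by Koksma's
inequality.
\end{proof}

For $d\ge3$ we have not determined the exact almost everywhere order, and we do
not claim that the exponent $1/4$ is sharp.

\end{document}
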